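\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ddb}{i\partial\bar\partial}

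\begin{document}

\title[Negatively pinched K\"ahler surfaces]{Negatively pinched K\"ahler surfaces without bounded holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete simply connected K\"ahler surface whose sectional curvature lies between two negative constants and on which every bounded holomorphic function is constant. In particular, the surface is not biholomorphic to a bounded domain. This answers questions of Wu, Greene--Wu, and Yau in the lowest dimension not covered by the uniformization theorem. In fact, every holomorphic function of sufficiently small exponential growth is constant, even though the metric is exactly complex hyperbolic outside a narrow cone of directions. The surface is assembled from infinitely many copies of one explicit Hartogs domain.
\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler manifold is called \emph{negatively pinched} if its sectional curvature lies between two negative constants. In complex dimension one, a complete simply connected manifold of this kind is biholomorphic to the disk. This paper is about the corresponding problem in several variables.

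\begin{question}\label{q:main}(Wu~\cite{W67}, Greene and Wu~\cite{GW79}, Yau~\cite{Y82})
Suppose $M$ is a complete simply connected negatively pinched K\"ahler manifold of dimension $d \geq 2$. Is $M$ biholomorphic to a bounded domain in $\Cb^d$? Does $M$ at least carry a non-constant bounded holomorphic function?
\end{question}

This question lies behind the attempts to recognize strongly pseudoconvex domains from their intrinsic geometry. Bland~\cite{B85,B89} produced a strongly pseudoconvex boundary at infinity, and with it bounded holomorphic functions, when the curvature tends to that of complex hyperbolic space at a controlled rate. Zimmer~\cite{Z17} showed that no rate is needed to detect strong pseudoconvexity of a bounded convex domain with $C^{2,\alpha}$ boundary; see also~\cite{BGZ18,Q26}. In those later results the domain is given in advance. Question~\ref{q:main} asks whether negative curvature alone can supply it.

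Manifolds as in Question~\ref{q:main} resemble bounded domains in many ways. They are Stein~\cite{GW79}, they have many bounded harmonic functions~\cite{A83,Su83}, and their Kobayashi, Bergman, and K\"ahler--Einstein metrics are all bi-Lipschitz to the given metric~\cite{WY20}. Two recent preprints go in the opposite direction. In~\cite{O26a} there is a negatively pinched threefold which admits no bounded holomorphic map to $\Cb^3$ with nowhere vanishing Jacobian. In~\cite{O26b} there is a manifold of large dimension with only constant bounded holomorphic functions, whose curvature is at most $-1$ but is unbounded below. Neither statement covers surfaces, and neither gives a pinched example without bounded holomorphic functions.

\subsection{The main result} We will show that both parts of Question~\ref{q:main} have a negative answer in dimension two. Let $\Bb \subset \Cb^2$ be the unit ball with its complex hyperbolic metric.

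\begin{theorem}\label{thm:main}(see Section~\ref{sec:proof})
There exists a complete simply connected K\"ahler surface $M$ with the following properties:
\begin{enumerate}
\item the sectional curvature of $M$ lies between two negative constants,
\item there is some $\epsilon>0$ such that: if $u : M \rightarrow \Cb$ is holomorphic, $o \in M$, and
\begin{align*}
\sup_{p \in M} \abs{u(p)} e^{-\epsilon \dist(o,p)} < \infty,
\end{align*}
then $u$ is constant,
\item some open subset of $M$ is holomorphically isometric to the cap
\begin{align*}
\{ (w,z) \in \Bb : \Real(w) > 9/10\}.
\end{align*}
\end{enumerate}
In particular, every bounded holomorphic function on $M$ is constant.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item The Carath\'eodory pseudo-distance of $M$ vanishes identically, so it cannot be added to the list of equivalent metrics in~\cite{WY20}. Also, every positive pluriharmonic function on $M$ is constant: it is the real part of a holomorphic function $u$, and $e^{-u}$ is bounded.
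\item The complement of any neighborhood of a point of $\partial \Bb$ can be moved into the cap by an automorphism. So, seen from a suitable base point, $M$ has constant holomorphic sectional curvature outside an arbitrarily narrow cone. Thus it is not enough to impose Bland's curvature hypothesis in most directions.
\item The pinching ratio in our construction is large and we do not estimate it. Our method says nothing about universal covers of compact manifolds.
\end{enumerate}
\end{remark}

The construction is essentially two dimensional, but extra variables can be carried along.

\begin{theorem}\label{thm:higher}(see Section~\ref{sec:higher})
For every $d \geq 2$ there is a complete simply connected K\"ahler manifold of dimension $d$ with properties (1) and (2) of Theorem~\ref{thm:main}.
\end{theorem}

\subsection{The idea of the proof} As in~\cite{Z17}, the obstruction is an exponential rate. Here it is the rate at which the derivative of a holomorphic function must grow along chains of holomorphic disks.

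The surface $M$ contains two families of disks, which we call \emph{axes} and \emph{spines}. Each spine is crossed by new axes at the points of a fine net, and each axis is crossed by new spines at the points of a fine net. A holomorphic function of controlled growth on a disk is bounded in terms of its values on such a net. So the derivative of $u$ along a spine is controlled by its derivatives normal to the next axes, and these are controlled by its derivatives along the next spines.

In the ball these two estimates yield nothing. We therefore replace a neighborhood of each axis by a Hartogs domain in which the spines have been stretched by a large factor $\delta^{-\sigma}$. The main work is to find a negatively pinched metric on this domain for which all other losses are bounded by a power of $\log(1/\delta)$. The derivative of $u$ must then grow by a definite factor in each generation, unless it vanishes.

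Several ingredients are borrowed. Stretching the fibers of a Hartogs domain over a dense enough sequence, in order to restrict its bounded holomorphic functions, is an idea of Sibony~\cite{Si75}. The metrics have the form introduced by Calabi~\cite{C79}, and we test the sign of their curvature in the manner of Mostow and Siu~\cite{MS80}. Lemma~\ref{lem:sampling} is an elementary case of the sampling theorems in~\cite{Se93}. For a Kobayashi and Bergman complete domain in $\Cb^2$ with only constant bounded holomorphic functions, see~\cite{SZ21}.

\subsection{Some notations}
\begin{enumerate}
\item Subscripts $w, \bar w$, and so on denote partial derivatives. The K\"ahler form $i\sum g_{j\bar k}\,dz_j \wedge d\bar z_k$ gives a vector $v$ the squared length $\sum g_{j \bar k} v_j \bar v_k$.
\item On the unit disk $\Db$, let $\psi_0(w) = -\log(1-\abs{w}^2)$ and $s_0 = (\psi_0)_{w\bar w} = e^{2\psi_0}$. The Poincar\'e metric is $s_0\abs{dw}^2$.
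\item For $a \in \Db$, let $m_a(\zeta) = (\zeta+a)/(1+\bar a \zeta)$. Then $D(a,t) := m_a(t\Db)$ is the pseudo-hyperbolic disk of radius $t$ about $a$, and
\begin{equation}\label{eq:mobius}
1-\abs{m_a(\zeta)}^2 = \abs{m_a'(\zeta)}(1-\abs{\zeta}^2) = \frac{(1-\abs{a}^2)(1-\abs{\zeta}^2)}{\abs{1+\bar a \zeta}^2}.
\end{equation}
\item Let $\omega_{\Bb} = -\ddb \log(1-\abs{w}^2-\abs{z}^2)$. For $0<b<1$, let
\begin{align*}
V_b = \{ (w,z) \in \Bb : 1-\abs{z}^2 < b\}.
\end{align*}
Notice that $\abs{w}^2<b$ on $V_b$.
\item Fix a smooth function $\chi : \Rb \rightarrow [0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.
\end{enumerate}

\section{Negatively curved metrics on Hartogs domains}\label{sec:curvature}

In this section we give a criterion for a metric on a Hartogs domain to be negatively pinched. The criterion puts no smallness condition on first derivatives, and this is what will keep our losses logarithmic.

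\subsection{A pinching condition} For a K\"ahler metric with local potential $\Phi$, the curvature tensor is
\begin{equation}\label{eq:curv}
R_{i\bar j k \bar l} = -\Phi_{i \bar j k \bar l} + \sum_{p,q} g^{p\bar q}\Phi_{ik\bar q}\Phi_{p \bar j \bar l}.
\end{equation}
Given a unitary frame and a Hermitian matrix $\xi = (\xi^{i\bar j})$, define
\begin{align*}
Q(\xi) = -\sum R_{i \bar j k \bar l}\,\xi^{i\bar j}\xi^{k \bar l} \quad \text{and} \quad \abs{\xi}^2 = \sum |\xi^{i \bar j}|^2.
\end{align*}

\begin{definition}
A K\"ahler metric is \emph{strongly pinched} on a set if there is some $C \geq 1$ such that $C^{-1}\abs{\xi}^2 \leq Q(\xi) \leq C\abs{\xi}^2$ at every point of the set and for every $\xi$.
\end{definition}

If $u,v$ are orthonormal over $\Rb$, then the sectional curvature of their span is $-Q(\xi)/2$, where $\xi^{j \bar k} = i(u_j \bar v_k - v_j \bar u_k)$. This matrix satisfies $2 \leq \abs{\xi}^2 \leq 4$. So a strongly pinched metric is negatively pinched. For $\omega_{\Bb}$ we have $Q(\xi) = \abs{\xi}^2+(\tr \xi)^2$, and continuity gives the following.

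\begin{observation}\label{obs:close}
There is some $\epsilon_0>0$ with the following property. Suppose $\omega$ is a closed real $(1,1)$-form defined near a set $E \subset \Bb$. Assume that, for every automorphism $\Psi$ of $\Bb$ with $\Psi(0) \in E$, the $2$-jet of $\Psi^*\omega - \omega_{\Bb}$ at $0$ has norm at most $\epsilon_0$. Then on $E$ we have $\frac12 \omega_{\Bb} \leq \omega \leq 2\omega_{\Bb}$, and $\omega$ is strongly pinched there with an absolute constant.
\end{observation}

\subsection{The metrics} Suppose $\psi$ and $h$ are smooth functions on $\Db$ with
\begin{align*}
s := \psi_{w \bar w} > 0 \quad \text{and} \quad h \geq 0.
\end{align*}
On the Hartogs domain $\Hc(\psi) = \{ (w,z) \in \Db \times \Cb : \abs{z}^2 < e^{-\psi(w)}\}$ consider the K\"ahler form
\begin{align*}
\omega_{\psi,h} = ih\, dw \wedge d\bar w - \ddb \log\left(e^{-\psi}-\abs{z}^2\right).
\end{align*}
Then $\Hc(\psi_0) = \Bb$ and $\omega_{\psi_0,0} = \omega_{\Bb}$. Define
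\begin{align*}
\mu = \frac{h}{s} \quad \text{and} \quad k = \frac{(\log s)_{w \bar w}}{s}.
\end{align*}
If $h$ and $s$ are regarded as conformal metrics, then these two functions do not depend on the choice of coordinate $w$. We will also use the quantities
\begin{gather*}
x = \frac{1}{1-\abs{z}^2e^{\psi}} \in [1,\infty), \qquad \Theta = x(x-1), \qquad P = h+xs, \\
q = \frac{s}{P} = \frac{1}{x+\mu}, \qquad \theta = xq = 1-\mu q.
\end{gather*}
Where $z \neq 0$, we put $t = \log\abs{z}^2+\psi$ and obtain
\begin{equation}\label{eq:metric}
\omega_{\psi,h} = iP\,dw \wedge d\bar w + i\Theta\, \partial t \wedge \bar\partial t.
\end{equation}

The next lemma is a direct calculation, which we carry out in the appendix. In it, and in the rest of this section, derivatives in $w$ are taken with $x$ held fixed.

\begin{lemma}\label{lem:components}
At a point with $z \neq 0$, there is a unitary frame for $\omega_{\psi,h}$ in which $\omega_{\psi,0}$ is diagonal with entries $\theta,1$, and in which $R_{1\bar 2 1 \bar 2} = R_{1 \bar 2 2 \bar 2} = 0$, $R_{2\bar 2 2 \bar 2} = -2$,
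\begin{align*}
A &:= -R_{1\bar 1 1 \bar 1} = P^{-1}(\log P)_{w \bar w} + 2\Theta q^2, \\
B &:= -R_{1 \bar 1 1 \bar 2} = (\Theta/P)^{1/2}\, q_w, \\
G &:= -R_{1 \bar 1 2 \bar 2} = (2x-1)q - \Theta q^2.
\end{align*}
\end{lemma}

We will also need the following identity. If $f_1,f_2>0$ and $\vartheta = f_1/(f_1+f_2)$, then
\begin{equation}\label{eq:logsum}
\big(\log(f_1+f_2)\big)_{w\bar w} = \vartheta (\log f_1)_{w \bar w} + (1-\vartheta)(\log f_2)_{w \bar w} + \vartheta(1-\vartheta)\abs{\Big(\log \frac{f_1}{f_2}\Big)_w}^2.
\end{equation}

\begin{proposition}\label{prop:criterion}
Suppose $E \subset \Db$ is open, $K \geq 0$, and:
\begin{enumerate}
\item $h>0$ and $(\log h)_{w \bar w} = 2s$ on $E$,
\item at each point of $E$, either $k=2$, or else $k \geq -K$ and $\mu \geq (K+2)^3$,
\item the functions $k$, $\mu$, $\abs{\mu_w}^2/s$, and $\mu_{w \bar w}/s$ are bounded on $E$.
\end{enumerate}
Then $\omega_{\psi,h}$ is strongly pinched on the part of $\Hc(\psi)$ over $E$.
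\end{proposition}

\begin{proof}
By continuity we can assume that $z \neq 0$. Write $\xi_1 = \xi^{1\bar 1}$, $\xi_2 = \xi^{2 \bar 2}$, and $\xi_3 = \xi^{1 \bar 2}$. By Lemma~\ref{lem:components},
\begin{align*}
Q(\xi) = A\xi_1^2 + 2\xi_2^2 + 2G\big(\xi_1\xi_2+\abs{\xi_3}^2\big) + 4\xi_1\Real(B\xi_3).
\end{align*}
We have
\begin{align*}
G = q^2\big(x^2+(2x-1)\mu\big), \qquad G-\theta = q^2(x-1)\mu, \qquad \abs{B}^2 = \Theta q^5 \abs{\mu_w}^2/s.
\end{align*}
In particular $\theta^2 \leq G \leq 1$. Completing squares gives
\begin{equation}\label{eq:squares}
Q(\xi) - (\theta\xi_1+\xi_2)^2 = \big(\xi_2+(G-\theta)\xi_1\big)^2 + 2G\abs{\xi_3+\frac{\overline{B}}{G}\xi_1}^2 + S\xi_1^2,
\end{equation}
where $S = A - \theta^2-(G-\theta)^2 - 2\abs{B}^2/G$. \medskip

\noindent \textbf{Claim:} $S \geq \theta^3/2$.

\begin{proof}[Proof of Claim:]
Apply~\eqref{eq:logsum} to $P = h+xs$. By (1) this gives
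\begin{align*}
A = q^2(2\mu+kx) + \frac{xq^3\abs{\mu_w}^2}{\mu s} + 2\Theta q^2.
\end{align*}
Since $G \geq 2(x-1)\mu q^2$, the middle term is at least $2\abs{B}^2/G$. Hence
\begin{align*}
q^{-2}S &\geq 2\mu+kx+2x(x-1)-x^2-(x-1)^2\mu^2q^2 \\
&= 2\mu+kx-1+(x-1)^2(1-\mu^2q^2).
\end{align*}
Now $1-\mu^2q^2 \geq 1-\mu q = \theta$ and $(x-1)^2\theta \geq x^2\theta-2x+1$. So
\begin{align*}
q^{-2}S \geq 2\mu+(k-2)x+x^2\theta.
\end{align*}
Since $q^2x^2\theta = \theta^3$, this proves the claim when $k=2$.

In the other case put $K' = K+2$. It is enough to show that $K'x \leq 2\mu+x^2\theta/2$. If $K'x \leq 2\mu$, this is clear. If $K'x>2\mu$, then $\theta \geq 1/(1+K'/2) \geq 1/K'$, and so
\begin{align*}
\frac{x^2\theta}{2} \geq \frac{x\mu}{K'^2} \geq K'x,
\end{align*}
because $\mu \geq K'^3$.
\end{proof}

By (3), $\theta \geq 1/(1+\mu)$ is bounded away from zero, and therefore so are $G$ and $S$. Since $q \leq 1$ and $\Theta q^2 \leq 1$, we have $\abs{B}^2 \leq \abs{\mu_w}^2/s$. Writing $P = s(x+\mu)$ gives
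\begin{align*}
A = qk + q^2\mu_{w\bar w}/s - q^3\abs{\mu_w}^2/s + 2\Theta q^2.
\end{align*}
So $A$ and $B$ are bounded. It follows that $Q$ is bounded above, and that the right side of~\eqref{eq:squares} is at least $c\abs{\xi}^2$ for some uniform $c>0$.
\end{proof}

\section{Nets and wells in the disk}\label{sec:disk}

\subsection{Sampling on nets} Let $\eta = 1/128$. For each $\rho \in (0,1)$, fix a maximal subset $\Lambda(\rho)$ of the annulus $\{ \rho \leq \abs{a}<1\}$ whose points have pairwise pseudo-hyperbolic distances at least $\eta$. As $a$ ranges over $\Lambda(\rho)$, the disks $D(a,\eta)$ cover the annulus, while the disks $D(a,\eta/2)$ are pairwise disjoint and form a locally finite family. By~\eqref{eq:mobius},
\begin{equation}\label{eq:depth}
1-\abs{w}^2 < 2(1-\rho^2) \quad \text{for } w \in D(a,\eta/2), \ a \in \Lambda(\rho).
\end{equation}

\begin{lemma}\label{lem:sampling}
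Suppose $f : \Db \rightarrow \Cb$ is holomorphic and $(1-\abs{w}^2)^2\abs{f(w)}$ is bounded. Then for every $\rho \in (0,1)$,
\begin{align*}
\max_{\abs{w} \leq \rho} \abs{f(w)} \leq \frac{2}{(1-\rho^2)^2} \sup_{a \in \Lambda(\rho)} (1-\abs{a}^2)^2\abs{f(a)}.
\end{align*}
\end{lemma}

\begin{proof}
Let $F(w) = (1-\abs{w}^2)^2\abs{f(w)}$ and $\beta = \sup_{\abs{w} \geq \rho} F(w)$. By the maximum principle,
\begin{equation}\label{eq:maxp}
\abs{f(w)} \leq \beta(1-\rho^2)^{-2} \quad \text{for } \abs{w} \leq \rho.
\end{equation}
Fix $a \in \Lambda(\rho)$. On $D(a,1/2)$ we have $1-\abs{w}^2 \leq 3(1-\rho^2)$, so~\eqref{eq:maxp} implies that $F \leq 9\beta$ there.

The holomorphic function $f_a = (m_a')^2\, (f \circ m_a)$ satisfies $F(m_a(\zeta)) = (1-\abs{\zeta}^2)^2\abs{f_a(\zeta)}$. Hence $\abs{f_a} \leq 16\beta$ on $\frac12\Db$, and the Schwarz lemma gives $\abs{f_a(\zeta)-f_a(0)} \leq 64\beta\abs{\zeta}$ there. Therefore $F \leq F(a)+\beta/2$ on $D(a,\eta)$. These disks cover the annulus, so $\beta \leq 2\sup_{\Lambda(\rho)} F$. Now apply~\eqref{eq:maxp}.
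\end{proof}

\subsection{Wells} Next we modify $\psi_0$ near the origin so that it becomes very negative there. The important point is that none of the constants depend on the depth of the well.

\begin{lemma}\label{lem:well}
There exist $\sigma,\kappa \in (0,1/2)$ and $K,C_1 \geq 1$ such that: for every sufficiently small $\delta>0$ there is a smooth function $\phi : \Db \rightarrow \Rb$, supported in $\{\abs{\zeta} \leq \eta/4\}$, for which $\widetilde\psi = \psi_0+\phi$ and $\widetilde s = \widetilde\psi_{\zeta\bar\zeta}$ satisfy
\begin{enumerate}
\item $2\sigma\log\delta - C_1 \leq \phi \leq C_1$,
\item $s_0/2 \leq \widetilde s \leq C_1\delta^{-2}s_0$,
\item $(\log \widetilde s)_{\zeta\bar\zeta} \geq -K\widetilde s$,
\item $e^{-\widetilde\psi(\zeta)} = \delta^{-2\sigma}\big(1-\sigma\delta^{-2}\abs{\zeta}^2\big)$ when $\abs{\zeta} \leq \kappa\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
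Let $\tau = \zeta/\delta$ and
\begin{align*}
\Gamma_\delta(\tau) = -\log(1-\sigma\abs{\tau}^2) - \sigma\log(1+\abs{\tau}^2) + \log(1-\delta^2\abs{\tau}^2).
\end{align*}
Define
\begin{align*}
\phi(\zeta) = \sigma\,\chi(8\abs{\zeta}/\eta)\log(\abs{\zeta}^2+\delta^2) + \chi(\abs{\tau}/\kappa)\,\Gamma_\delta(\tau).
\end{align*}
The first summand lies in $[2\sigma\log\delta,0]$ and the second is bounded, which gives (1). Substitution gives (4). We check (2) and (3) in three regions. Both are clear when $\abs{\zeta}>\eta/4$.

When $\eta/8 \leq \abs{\zeta} \leq \eta/4$, the function $\phi/\sigma$ is bounded in $C^4$ independently of $\sigma$ and $\delta$. Fix $\sigma$ so small that $\widetilde s \geq s_0/2$ there. Since $\widetilde s$ is bounded in $C^2$, the remaining estimates follow.

When $2\kappa\delta < \abs{\zeta} < \eta/8$, we have $\widetilde s = s_0+s_1$ where $s_1 = \sigma\delta^2(\abs{\zeta}^2+\delta^2)^{-2}$. This gives (2). Since $(\log s_0)_{\zeta\bar\zeta}>0$ and $(\log s_1)_{\zeta\bar\zeta} = -2s_1/\sigma$, identity~\eqref{eq:logsum} gives $(\log \widetilde s)_{\zeta\bar\zeta} \geq -2\widetilde s/\sigma$.

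Finally, on $\{\abs{\tau} \leq 2\kappa\}$ the function $\widetilde\psi - 2\sigma\log\delta$ converges in $C^4$, as a function of $\tau$, to
\begin{align*}
\sigma\log(1+\abs{\tau}^2) + \chi(\abs{\tau}/\kappa)\Gamma_0(\tau)
\end{align*}
when $\delta \rightarrow 0$. Since $\Gamma_0(\tau) = {\rm O}(\abs{\tau}^4)$, applying $\partial_\tau\partial_{\bar\tau}$ to this limit gives $\sigma+{\rm O}(\kappa^2)$. Fix $\kappa$ so that this is at least $\sigma/2$. Then, for small $\delta$, the function $\delta^2\widetilde s = \widetilde\psi_{\tau\bar\tau}$ is at least $\sigma/4$ and is bounded in $C^2$ as a function of $\tau$. This gives (2). It also gives (3), which is invariant under rescaling the coordinate.
\end{proof}

\section{The building block}\label{sec:block}

Fix radii $0<r_1<r_2<r_3<1$ with $1-r_1^2 \leq (\eta/4)^2$. In this section we construct a Hartogs domain which agrees with the ball over $\{\abs{w}<r_2\}$, has very long fibers over a net, and agrees with the ball again near the boundary circle of each long fiber.

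\begin{proposition}\label{prop:block}
There exist $\sigma,b \in (0,1/2)$ such that the following holds for every sufficiently small $\delta>0$. Let
\begin{align*}
n = \lceil (\log\delta)^2 \rceil \quad \text{and} \quad \Lambda = \Lambda\big(\sqrt{1-1/n}\,\big).
\end{align*}
Then there is a smooth function $\psi$ on $\Db$ and a complete strongly pinched K\"ahler metric $\omega$ on $\Hc = \Hc(\psi)$ such that:
\begin{enumerate}
\item Over $\{\abs{w}<r_2\}$ we have $\psi = \psi_0$ and $\omega = \omega_{\Bb}$.
\item For each $a \in \Lambda$ there is an injective proper map
\begin{align*}
\iota_a : \{ (w',z') \in \Bb : \abs{w'}^2 \leq b\} \rightarrow \Hc
\end{align*}
which is holomorphic near this set and has image over $D(a,\eta/2) \subset \{\abs{w}>r_3\}$. It satisfies $\iota_a^*\omega = \omega_{\Bb}$ on $V_b$, the set $\iota_a(V_b)$ does not meet $\{z=0\}$, and
\begin{equation}\label{eq:stretch}
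\iota_a(0,z') = \Big(a, \ \delta^{-\sigma}(1-\abs{a}^2)^{1/2}z'\Big).
\end{equation}
\item There is some $L \geq 1$, depending on $\delta$, such that the maps $w \mapsto (w,0)$ and $z' \mapsto \iota_a(0,z')$ are $L$-Lipschitz for the Poincar\'e metric, and $\partial/\partial z$ has length at most $L(1-\abs{w}^2)^{-1/2}$ at $(w,0)$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of the section.

\subsection{A first metric} With the notation of Lemma~\ref{lem:well}, define
\begin{align*}
\psi = \psi_0 + \sum_{a \in \Lambda} \phi \circ m_a^{-1}.
\end{align*}
We call the disks $D(a,\eta/2)$, $a \in \Lambda$, the \emph{wells}. By~\eqref{eq:depth}, when $\delta$ is small they lie in $\{\abs{w}>r_3\}$, and on them
\begin{align*}
\abs{w}^{2n} \geq (1-2/n)^n \geq e^{-3}.
\end{align*}
Fix a smooth function $\chi_0 : \Db \rightarrow [0,1]$ which equals $0$ when $\abs{w} \leq r_2$ and $1$ when $\abs{w} \geq r_3$. Then let
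\begin{align*}
\lambda = (K+2)^3C_1e^{3+2C_1} \quad \text{and} \quad h = \lambda\,\delta^{-2-4\sigma}\chi_0(w)\abs{w}^{2n}e^{2\psi}.
\end{align*}

\begin{lemma}\label{lem:first}
For small $\delta$, the metric $\omega_{\psi,h}$ is complete and strongly pinched.
\end{lemma}

\begin{proof}
On $\{\abs{w} \leq r_3\}$ we have $\psi = \psi_0$, and the $C^2$ norm of $h$ is ${\rm O}(\delta^{-4}n^2r_3^{2n})$. This tends to $0$ with $\delta$. If $\Psi$ is an automorphism of $\Bb$, then $\abs{w \circ \Psi} \leq 1$, so the derivatives of $w\circ\Psi$ at $0$ are bounded by absolute constants. Hence Observation~\ref{obs:close} applies over $\{\abs{w} \leq r_3\}$ when $\delta$ is small.

On $E = \{\abs{w}>r_3\}$ we use Proposition~\ref{prop:criterion}. Condition (1) holds since $\log\abs{w}$ is harmonic there. Outside the wells we have $k=2$ and $\mu = \lambda\delta^{-2-4\sigma}\abs{w}^{2n}$. On the well about $a$, in terms of $\zeta = m_a^{-1}(w)$, we have $k \geq -K$ and
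\begin{equation}\label{eq:mu}
\mu = \lambda\,\delta^{-2-4\sigma}\abs{w}^{2n}e^{2\phi(\zeta)}\,\frac{s_0(\zeta)}{\widetilde s(\zeta)}.
\end{equation}
By parts (1) and (2) of Lemma~\ref{lem:well}, this is at least $\lambda e^{-3-2C_1}/C_1 = (K+2)^3$. So condition (2) holds.

For condition (3), the constants may depend on $\delta$. The functions $k$ and $\mu/\abs{w}^{2n}$ are constant outside the wells, and on every well they are given by the same smooth functions of $\zeta$. The function $w^n$ is holomorphic and bounded, so its derivative is bounded in the Poincar\'e metric. Since $s \geq s_0/2$, condition (3) follows.

Finally, since $P \geq s_0/2$, formula~\eqref{eq:metric} shows that $\operatorname{arctanh}\abs{w}$ is Lipschitz. It also shows that $\partial \log x = (x-1)\partial t$ has length at most one. So $\operatorname{arctanh}\abs{w}+\log x$ is a proper Lipschitz function on $\Hc$, and the metric is complete.
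\end{proof}

\subsection{The long fibers} Fix $a \in \Lambda$ and let $\kappa' = \kappa\sqrt\sigma$. For $(w',z') \in \Bb$ with $\abs{w'}<\kappa'$, put $\zeta = \delta w'/\sqrt\sigma$ and define
\begin{align*}
\iota_a(w',z') = \left( m_a(\zeta), \ \frac{(1-\abs{a}^2)^{1/2}}{1+\bar a\zeta}\,\delta^{-\sigma}z' \right).
\end{align*}
This map satisfies~\eqref{eq:stretch}. If $(w,z) = \iota_a(w',z')$, then~\eqref{eq:mobius} and part (4) of Lemma~\ref{lem:well} give
\begin{align*}
e^{-\psi(w)}-\abs{z}^2 = \frac{(1-\abs{a}^2)\delta^{-2\sigma}}{\abs{1+\bar a\zeta}^2}\left(1-\abs{w'}^2-\abs{z'}^2\right).
\end{align*}
So $\iota_a$ is a biholomorphism onto the part of $\Hc$ over $D(a,\kappa\delta)$, and $\iota_a^*\omega_{\psi,0} = \omega_{\Bb}$.

On this disk we have
\begin{align*}
e^{2\phi(\zeta)}s_0(\zeta) = \delta^{4\sigma}s_0(w') \quad \text{and} \quad \widetilde s(\zeta) = \sigma\delta^{-2}s_0(w').
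\end{align*}
So the powers of $\delta$ in~\eqref{eq:mu} cancel, and
\begin{align*}
\iota_a^*\omega_{\psi,h} = \omega_{\Bb} + \frac{\lambda}{\sigma}\abs{w^n}^2s_0(w')\, i\,dw' \wedge d\bar w'.
\end{align*}
Here $w^n$ is a holomorphic function of $w'$ of modulus less than one. Thus, on compact subsets of $\{\abs{w'}<\kappa'\}$, the last coefficient and all its derivatives are bounded independently of $a$ and $\delta$. By taking the logarithmic potential of a cutoff of this coefficient, we find a real function $\Phi_a(w')$ such that
\begin{align*}
\iota_a^*\omega_{\psi,h} = \omega_{\Bb} + \ddb\Phi_a \quad \text{over } \{\abs{w'} \leq \kappa'/2\},
\end{align*}
$\Phi_a(0)=0$, and the $C^4$ norm of $\Phi_a$ is bounded independently of $a$ and $\delta$.

For small $b>0$, let
\begin{align*}
\chi_b = \chi\big((1-\abs{z'}^2)/b\big) \quad \text{and} \quad E_b = \{ (w',z') \in \Bb : 1-\abs{z'}^2 \leq 2b\}.
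\end{align*}
On $E_b$ we have $\abs{w'}^2 \leq 2b$. So $\iota_a(\chi_b\Phi_a)$, meaning $(\chi_b\Phi_a)\circ\iota_a^{-1}$ extended by zero, is a smooth function on $\Hc$ supported in the closed set $\iota_a(E_b)$. These sets lie over different wells, so we can define
\begin{align*}
\omega = \omega_{\psi,h} - \sum_{a \in \Lambda} \ddb\, \iota_a(\chi_b\Phi_a).
\end{align*}
Near $E_b$ we have $\iota_a^*\omega = \omega_{\Bb}+\ddb\big((1-\chi_b)\Phi_a\big)$. In particular $\iota_a^*\omega = \omega_{\Bb}$ on $V_b$.

\begin{lemma}
There is some $b>0$, independent of $a$ and $\delta$, such that Observation~\ref{obs:close} applies on $E_b$ to both $\iota_a^*\omega_{\psi,h}$ and $\iota_a^*\omega$.
\end{lemma}

\begin{proof}
Suppose $\Psi$ is an automorphism of $\Bb$ with $\Psi(0) \in E_b$. The function $z' \circ \Psi$ maps $\Bb$ into $\Db$. So by the Schwarz--Pick lemma, on $\frac12\Bb$ both $1-\abs{z' \circ \Psi}^2$ and the oscillation of $z' \circ \Psi$ are ${\rm O}(b)$. It follows that $w' \circ \Psi = {\rm O}(\sqrt b)$ there.

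By the Cauchy estimates, the derivatives of $z' \circ \Psi$ at $0$ are ${\rm O}(b)$ and those of $w' \circ \Psi$ are ${\rm O}(\sqrt b)$. Hence the $4$-jet of $\chi_b \circ \Psi$ at $0$ is ${\rm O}(1)$. Since $\Phi_a(0)=0$, the $4$-jet of $\Phi_a \circ \Psi$ is ${\rm O}(\sqrt b)$. All the implied constants are independent of $a$, $\delta$, $b$, and $\Psi$, so any sufficiently small $b$ works.
\end{proof}

Fix such a $b$. By this lemma and Lemma~\ref{lem:first}, $\omega$ is strongly pinched and
\begin{align*}
\tfrac14\omega_{\psi,h} \leq \omega \leq 4\omega_{\psi,h}.
\end{align*}
So $\omega$ is complete. Parts (1) and (2) of Proposition~\ref{prop:block} hold by construction.

It is enough to check part (3) for $\omega_{\psi,h}$. This metric restricts to the Poincar\'e metric on each fiber. Along $\{z=0\}$ it equals $(h+s)\abs{dw}^2+e^{\psi}\abs{dz}^2$. Since $(h+s)/s_0$ is bounded and $\psi \leq \psi_0+C_1$, part (3) follows. This completes the proof of Proposition~\ref{prop:block}. \qed

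\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

The constants $\sigma$ and $b$ in Proposition~\ref{prop:block} do not depend on $\delta$, and $n = \lceil(\log\delta)^2\rceil$. So we can fix $\delta$ small enough that the proposition applies and
\begin{equation}\label{eq:gain}
256\, b^{-2}n^2\delta^{\sigma}<1.
\end{equation}
Let $(\Hc,\omega)$ be the resulting block.

\subsection{Spines and sockets} We first mark the places in $\Bb$ and $\Hc$ where new blocks will be attached.

For $l \geq 1$, let $U_l$ be a unitary map which takes $\{w=0\}$ to the line $\{w=2^{-l}z\}$. Pick $b_l \in (0,2^{-l})$ so small that
\begin{align*}
U_l(V_{b_l}) \subset \left\{ \abs{z}>1/2, \ \abs{w/z-2^{-l}}<2^{-l-2} \right\}.
\end{align*}
These sets are pairwise disjoint, and each of them meets only one of the lines.

An \emph{end} of $\Bb$ is one of the pairs $(U_l,b_l)$, and an \emph{end} of $\Hc$ is one of the pairs $(\iota_a,b)$ with $a \in \Lambda$. So an end $(\iota,b')$ gives a holomorphic isometric embedding of $V_{b'}$. Its \emph{spine} is the holomorphic disk
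\begin{align*}
\beta_\iota(z) = \iota(0,z), \quad z \in \Db.
\end{align*}

For $c \in \Db$, consider the automorphism
\begin{align*}
S_c(w,z) = \left( \frac{(1-\abs{c}^2)^{1/2}\,w}{1+\bar c z}, \ m_c(z) \right)
\end{align*}
of $\Bb$. It maps $Z := \{ (w,z) \in \Bb : \abs{z}<\eta/2\}$ onto $\{ (w,z) \in \Bb : z \in D(c,\eta/2)\}$. The \emph{sockets} of an end $(\iota,b')$ are the maps
\begin{align*}
j = \iota \circ S_c|_Z \quad \text{where} \quad c \in \Lambda\big(\sqrt{1-b'/2}\,\big).
\end{align*}
By~\eqref{eq:depth} we have $S_c(Z) \subset V_{b'}$, so each socket is a holomorphic isometric embedding of $Z$. Distinct sockets have disjoint images.

By the choice of $r_1$, the set $\{ (w,z) \in \Bb : \abs{w} \geq r_1\}$ lies in $\{\abs{z} \leq \eta/4\} \subset Z$. Its images under the sockets form a locally finite family of closed sets. These images do not meet any spine, and in $\Hc$ they do not meet $\{z=0\}$.

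\subsection{The surface} Let $\Bb^\circ$ and $\Hc^\circ$ be obtained from $\Bb$ and $\Hc$ by deleting $j(\{\abs{w} \geq r_2\})$ for every socket $j$. Define
\begin{align*}
\Pc = \Hc^\circ \cap \{\abs{w}>r_1\} \quad \text{and} \quad \Ac = \{ (w,z) \in \Bb : r_1<\abs{w}<r_2\}.
\end{align*}
By part (1) of Proposition~\ref{prop:block}, the \emph{collar} $\Ac$ is an open subset of both $Z$ and $\Pc$, with the same K\"ahler structure.

We build $M$ from pieces. The only piece of generation zero is $\Bb^\circ$. For each socket $j$ of each piece of generation $m$, take a new copy $\Pc_j$ of $\Pc$, and attach it by identifying $\Ac \subset \Pc_j$ with $j(\Ac)$. These copies are the pieces of generation $m+1$. Let $M$ be the union of all the pieces.

\begin{lemma}\label{lem:M}
$M$ is a complete, simply connected, strongly pinched K\"ahler surface.
\end{lemma}

\begin{proof}
There are countably many pieces, and they overlap only in the collars, which are pairwise disjoint. A sequence which leaves every compact subset of a collar can converge in the older piece only if $\abs{w} \rightarrow r_1$, and in the newer piece only if $\abs{w} \rightarrow r_2$. So $M$ is Hausdorff. The gluing maps are holomorphic isometries, so $M$ is a K\"ahler surface. It is strongly pinched because each piece is an open subset of $\Bb$ or of $\Hc$.

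Fix $r_* \in (r_1,r_2)$ and call $\{\abs{w}=r_*\}$ the middle wall of a collar. The map $w : \Bb \rightarrow \Db$ is $1$-Lipschitz. So there is some $d_0>0$ such that every path from the middle wall to either side of the collar has length greater than $d_0$. Each point of $M$ lies in the part of some piece which is cut out by the middle walls. A geodesic of length $d_0$ issuing from this point, in the complete manifold $\Bb$ or $\Hc$, stays in that piece. Thus every geodesic in $M$ can be extended by a fixed length, and $M$ is complete.

Let $M_m$ be the union of the pieces of generation at most $m$. Let $\widehat M_m$ be obtained from $M_m$ by restoring the sets deleted from the pieces of generation $m$. The maps $(w,z) \mapsto (w,e^{\psi_0/2}z)$ and $(w,z) \mapsto (w,e^{\psi/2}z)$ identify $\Bb$ and $\Hc$ smoothly with $\Db \times \Db$, and they agree on $\Ac$. So $\widehat M_{m+1}$ is diffeomorphic to $\widehat M_m$, and hence to $\widehat M_0 = \Bb$. In these product coordinates, $\{\abs{w}>r_1\}$ can be shrunk onto $\Ac$ by a diffeomorphism which is the identity near $\{\abs{w}=r_1\}$. So $M_m$ is diffeomorphic to $\widehat M_m$. Thus $M$ is an increasing union of simply connected open sets.
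\end{proof}

This proves part (1) of Theorem~\ref{thm:main}. The sets deleted from $\Bb$ lie in $\{\abs{z}>1/2\}$, which does not meet $\{\Real(w)>9/10\}$. This proves part (3).

From now on, ends and sockets are those of the pieces of $M$. Every spine lies in its piece, and so is a holomorphic disk in $M$. Each socket $j$ also determines a holomorphic disk $\alpha_j : \Db \rightarrow M$, its \emph{axis}, by
\begin{align*}
\alpha_j(w) = \begin{cases} j(w,0) & \text{if } \abs{w}<r_2, \\ (w,0) \in \Pc_j & \text{if } \abs{w}>r_1. \end{cases}
\end{align*}
The coordinate fields $\partial/\partial z$ on $Z$ and on $\Pc_j$ agree on the collar. So they define a holomorphic vector field $\nu_j$ along $\alpha_j$.

By Proposition~\ref{prop:block}, all axes and spines are $L$-Lipschitz, $\abs{\nu_j(0)}=1$, and $\abs{\nu_j(w)} \leq L(1-\abs{w}^2)^{-1/2}$.

\subsection{Holomorphic functions} We now prove part (2) with $\epsilon = 2/L$. The hypothesis does not depend on the base point, so let $o$ be the origin of $\Bb^\circ$ and define
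\begin{align*}
N(p) = e^{\epsilon\dist(o,p)}.
\end{align*}
If $\gamma$ is an axis or a spine, then
\begin{equation}\label{eq:weight}
N(\gamma(w)) \leq e^{2\operatorname{arctanh}\abs{w}}\,N(\gamma(0)) \leq \frac{4N(\gamma(0))}{1-\abs{w}^2}.
\end{equation}

Suppose $u$ is holomorphic on $M$ and $\abs{u}/N$ is bounded. The real and imaginary parts of $u$ are harmonic, and the Ricci curvature is bounded below. So the gradient estimate of Cheng and Yau~\cite{CY75} bounds $\abs{du}(p)$ by a constant times the supremum of $\abs{u}$ on the unit ball about $p$. Hence $\abs{du}/N$ is bounded.

For each socket $j$ and each end $(\iota,b')$, define holomorphic functions on $\Db$ by
\begin{align*}
f_j = du(\nu_j) \quad \text{and} \quad g_\iota = (u \circ \beta_\iota)'.
\end{align*}
By~\eqref{eq:weight}, we have $f_j(w) = {\rm O}\big((1-\abs{w}^2)^{-3/2}\big)$ and $g_\iota(z) = {\rm O}\big((1-\abs{z}^2)^{-2}\big)$. So Lemma~\ref{lem:sampling} applies to all of these functions. Moreover
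\begin{align*}
\Ec := \sup_j \frac{\abs{f_j(0)}}{N(\alpha_j(0))} < \infty,
\end{align*}
where the supremum is over the sockets of all generations. \medskip

\noindent \textbf{Claim 1:} If $(\iota,b')$ is an end, then
\begin{align*}
\abs{g_\iota(z)} \leq 32\,(b')^{-2}\,\Ec\, N(\beta_\iota(0)) \quad \text{when } \abs{z}^2 \leq 1-b'/2.
\end{align*}

\begin{proof}[Proof of Claim 1:]
Let $j = \iota \circ S_c|_Z$ be a socket of this end. Since $S_c(0,z) = (0,m_c(z))$, we have $\alpha_j(0) = \beta_\iota(c)$ and $f_j(0) = (1-\abs{c}^2)g_\iota(c)$. So by~\eqref{eq:weight},
\begin{align*}
(1-\abs{c}^2)^2\abs{g_\iota(c)} \leq (1-\abs{c}^2)\,\Ec\,N(\beta_\iota(c)) \leq 4\,\Ec\,N(\beta_\iota(0)).
\end{align*}
Now apply Lemma~\ref{lem:sampling} with $1-\rho^2 = b'/2$.
\end{proof}

\noindent \textbf{Claim 2:} $\Ec=0$.

\begin{proof}[Proof of Claim 2:]
Fix a socket $j$. For $a \in \Lambda$, let $(\iota,b)$ be the end of $\Pc_j$ given by $\iota_a$. By~\eqref{eq:stretch}, we have $\beta_\iota(0) = \alpha_j(a)$ and
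\begin{align*}
g_\iota(0) = \delta^{-\sigma}(1-\abs{a}^2)^{1/2}f_j(a).
\end{align*}
So Claim 1 and~\eqref{eq:weight} give
\begin{align*}
(1-\abs{a}^2)^2\abs{f_j(a)} &\leq 32\,b^{-2}\delta^\sigma(1-\abs{a}^2)^{3/2}\,\Ec\,N(\alpha_j(a)) \\
&\leq 128\,b^{-2}\delta^\sigma\,\Ec\,N(\alpha_j(0)).
\end{align*}
By Lemma~\ref{lem:sampling} with $1-\rho^2 = 1/n$,
\begin{align*}
\abs{f_j(0)} \leq 256\,b^{-2}n^2\delta^\sigma\,\Ec\,N(\alpha_j(0)).
\end{align*}
Taking the supremum over $j$ gives $\Ec \leq 256\,b^{-2}n^2\delta^\sigma\Ec$. Since $\Ec$ is finite, \eqref{eq:gain} forces $\Ec=0$.
\end{proof}

By the two claims, $u$ is constant on every spine. In particular, near the origin of $\Bb^\circ$ the function $u-u(o)$ vanishes on each of the lines $\{w=2^{-l}z\}$. Then so does each homogeneous term of its Taylor series. A homogeneous polynomial in two variables which vanishes on infinitely many lines is zero. So $u$ is constant near $o$, and hence on $M$. This completes the proof of Theorem~\ref{thm:main}. \qed

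\section{The proof of Theorem~\ref{thm:higher}}\label{sec:higher}

Now let $z = (z_1,\widehat z) \in \Cb \times \Cb^{d-2}$ and let $\Bb$ be the unit ball in $\Cb^d$. Define $\Hc(\psi)$ and $\omega_{\psi,h}$ by the same formulas, with $\abs{z}$ the Euclidean norm. We use the same functions $\psi$ and $h$. Three points in the argument need attention.

\subsection{The curvature criterion} By unitary symmetry in $z$, it is enough to prove Proposition~\ref{prop:criterion} at points with $\widehat z=0$ and $z_1 \neq 0$. With $\Delta = e^{-\psi}-\abs{z_1}^2$, the potential of $\omega_{\psi,h}$ is the two dimensional potential plus
\begin{align*}
\frac{\abs{\widehat z}^2}{\Delta} + \frac{\abs{\widehat z}^4}{2\Delta^2} + {\rm O}\big(\abs{\widehat z}^6\big).
\end{align*}
Extend the frame of Lemma~\ref{lem:components} by unit vectors in the $\widehat z$ directions, labeled by Greek letters. By~\eqref{eq:curv}, the components with only Latin indices are unchanged. The other non-zero components, up to the K\"ahler symmetries, are
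\begin{align*}
-R_{i \bar j \alpha \bar\beta} = (-\log\Delta)_{i \bar j}\,\delta_{\alpha\beta} \quad \text{and} \quad -R_{\alpha\bar\beta\gamma\bar\tau} = \delta_{\alpha\beta}\delta_{\gamma\tau}+\delta_{\alpha\tau}\delta_{\gamma\beta}.
\end{align*}
By Lemma~\ref{lem:components}, the matrix $(-\log\Delta)_{i\bar j}$ is diagonal with entries $\theta,1$. So if $\widehat\xi = (\xi^{\alpha\bar\beta})$ and $Q_2$ denotes the two dimensional form, then
\begin{align*}
Q(\xi) = \big(Q_2(\xi)-(\theta\xi_1+\xi_2)^2\big) &+ \big(\theta\xi_1+\xi_2+\tr\widehat\xi\,\big)^2 + |\widehat\xi\,|^2 \\
&+ 2\sum_\alpha\big(\theta|\xi^{1\bar\alpha}|^2+|\xi^{2\bar\alpha}|^2\big).
\end{align*}
The first term is~\eqref{eq:squares}, which we showed to be uniformly positive definite in $\xi_1,\xi_2,\xi_3$. Since $\theta$ is bounded away from zero, Proposition~\ref{prop:criterion} holds in every dimension.

\subsection{The block and the gluing} Use $z_1$ in place of $z$ in the definitions of $V_b$, $E_b$, $\chi_b$, $Z$, and $\nu_j$. The maps $\iota_a$ are given by the same formula. The automorphism $S_c$ acts on $(w,z_1)$ as before, and multiplies $\widehat z$ by the same factor as $w$. The spine of an end is $z_1 \mapsto \iota(0,z_1,0)$. The metric dominates the right side of~\eqref{eq:metric}, which is all that the proof of completeness in Lemma~\ref{lem:first} uses. With these conventions, Section~\ref{sec:block}, Lemma~\ref{lem:M}, and Claims 1 and 2 go through unchanged.

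\subsection{The initial lines} Pick pairwise disjoint non-empty open sets $O_1,O_2,\dots$ in $\mathbb{P}^{d-1}$. In $O_m$, pick finitely many lines such that no non-zero homogeneous polynomial of degree $m$ vanishes on all of them. The lines obtained in this way have pairwise disjoint neighborhoods in $\mathbb{P}^{d-1}$. So we can use them as the spines in $\Bb$, with $b_l \rightarrow 0$ chosen so that each $U_l(V_{b_l})$ projects into the corresponding neighborhood. A holomorphic germ which is constant on all of these lines is constant. This completes the proof of Theorem~\ref{thm:higher}. \qed

\appendix

\section{The curvature of the Hartogs metrics}

In this section we verify Lemma~\ref{lem:components}.

\begin{proof}[Proof of Lemma~\ref{lem:components}]
Replacing $z$ by $ze^{p(w)}$, with $p$ holomorphic, changes $\psi$ by a harmonic function and leaves $x$, $s$, and the metric unchanged. So we can assume that $\psi_w = \psi_{ww}=0$ at the given point.

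Use the coordinates $w$ and $v = \log z$, so that $t = v+\bar v+\psi$. A local potential for $\omega_{\psi,h}$ is
\begin{align*}
\Phi = \Phi_0(w)+\psi(w)+F(t),
\end{align*}
where $(\Phi_0)_{w\bar w} = h$ and $F(t) = -\log(1-e^t)$. Since $dx/dt = \Theta$, we have
\begin{align*}
F' = x-1, \quad F'' = \Theta, \quad F''' = (2x-1)\Theta, \quad F'''' = \big((2x-1)^2+2\Theta\big)\Theta.
\end{align*}
At the given point the metric is diagonal, with $\Phi_{w\bar w} = P$ and $\Phi_{v\bar v} = \Theta$. The form $\omega_{\psi,0}$ is also diagonal, with entries $xs = \theta P$ and $\Theta$. The third derivatives are
\begin{gather*}
\Phi_{ww\bar w} = P_w, \qquad \Phi_{wv\bar w} = \Theta s, \qquad \Phi_{vv\bar v} = (2x-1)\Theta, \\
\Phi_{ww\bar v} = \Phi_{wv\bar v} = \Phi_{vv\bar w} = 0,
\end{gather*}
and the fourth derivatives are
\begin{gather*}
\Phi_{w\bar w w \bar w} = P_{w\bar w}+2\Theta s^2, \qquad \Phi_{w\bar w w \bar v} = \Theta s_w, \qquad \Phi_{w\bar w v \bar v} = (2x-1)\Theta s, \\
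\Phi_{w\bar v w \bar v} = \Phi_{w \bar v v \bar v} = 0, \qquad \Phi_{v\bar v v \bar v} = F''''.
\end{gather*}
Substituting into~\eqref{eq:curv} gives $R_{w\bar v w \bar v} = R_{w \bar v v \bar v} = 0$ and
\begin{align*}
-R_{w\bar w w \bar w} &= P(\log P)_{w\bar w}+2\Theta s^2, & -R_{w \bar w w \bar v} &= \Theta P\,(s/P)_w, \\
-R_{w\bar w v \bar v} &= (2x-1)\Theta s - \Theta^2s^2/P, & -R_{v \bar v v \bar v} &= 2\Theta^2.
\end{align*}
The lemma follows by passing to the unitary frame $P^{-1/2}\partial_w$, $\Theta^{-1/2}\partial_v$.
\end{proof}

\begin{thebibliography}{BGZ18}

\bibitem[And83]{A83} M.~T. Anderson. The Dirichlet problem at infinity for manifolds of negative curvature. \emph{J. Differential Geom.} 18, 1983.

\bibitem[Bla85]{B85} J. Bland. On the existence of bounded holomorphic functions on complete K\"ahler manifolds. \emph{Invent. Math.} 81, 1985.

\bibitem[Bla89]{B89} J. Bland. Bounded imbeddings of open K\"ahler manifolds in $\Cb^N$. \emph{Duke Math. J.} 58, 1989.

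\bibitem[BGZ18]{BGZ18} F. Bracci, H. Gaussier, and A. Zimmer. The geometry of domains with negatively pinched K\"ahler metrics. arXiv:1810.11389.

\bibitem[Cal79]{C79} E. Calabi. M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes. \emph{Ann. Sci. \'Ecole Norm. Sup.} 12, 1979.

\bibitem[CY75]{CY75} S.~Y. Cheng and S.-T. Yau. Differential equations on Riemannian manifolds and their geometric applications. \emph{Comm. Pure Appl. Math.} 28, 1975.

\bibitem[GW79]{GW79} R.~E. Greene and H. Wu. \emph{Function theory on manifolds which possess a pole}. Lecture Notes in Math. 699, Springer, 1979.

\bibitem[MS80]{MS80} G.~D. Mostow and Y.-T. Siu. A compact K\"ahler surface of negative curvature not covered by the ball. \emph{Ann. of Math.} 112, 1980.

\bibitem[Ope26a]{O26a} OpenAI. A negatively pinched K\"ahler threefold without bounded holomorphic coordinates. Preprint, github.com/openai/math, 2026.

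\bibitem[Ope26b]{O26b} OpenAI. One-sided negative sectional curvature and the holomorphic Liouville property. Preprint, github.com/openai/math, 2026.

\bibitem[Qin26]{Q26} X. Qin. Normal limits of the squeezing function and strict pseudoconvexity. arXiv:2611.16703.

\bibitem[Sei93]{Se93} K. Seip. Beurling type density theorems in the unit disk. \emph{Invent. Math.} 113, 1993.

\bibitem[SZ21]{SZ21} N. Shcherbina and L. Zhang. A Kobayashi and Bergman complete domain without bounded representations. \emph{Math. Ann.} 381, 2021.

\bibitem[Sib75]{Si75} N. Sibony. Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory. \emph{Invent. Math.} 29, 1975.

\bibitem[Sul83]{Su83} D. Sullivan. The Dirichlet problem at infinity for a negatively curved manifold. \emph{J. Differential Geom.} 18, 1983.

\bibitem[Wu67]{W67} H. Wu. Normal families of holomorphic mappings. \emph{Acta Math.} 119, 1967.

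\bibitem[WY20]{WY20} D. Wu and S.-T. Yau. Invariant metrics on negatively pinched complete K\"ahler manifolds. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem[Yau82]{Y82} S.-T. Yau. Problem section. In \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982.

\bibitem[Zim17]{Z17} A. Zimmer. Characterizing strong pseudoconvexity, obstructions to biholomorphisms, and Lyapunov exponents. arXiv:1703.01511.

\end{thebibliography}

\end{document}
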